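\documentclass{article}
\usepackage{amssymb,amsmath}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\def\Z{{\mathbb Z}}
\def\T{{\cal T}}
\def\cO{{\cal O}}
\def\cC{{\cal C}}
\def\cG{{\cal G}}
\def\Vt{{\rm Vert}}
\def\Abs{{\rm Abs}}
\def\Hier{{\rm Hier}}
\def\wt{\widetilde}
\def\ge{\geqslant}
\def\le{\leqslant}

\newcounter{sec}
\renewcommand{\theequation}{\arabic{sec}.\arabic{equation}}
\def\sect#1{\bigskip\addtocounter{sec}{1}\setcounter{equation}{0}%
{\large\bf \arabic{sec}. #1}\par\medskip}

\begin{center}
{\Large Parabolic subgroups of groups of hierarchomorphisms\\
and quasi-isometries that destroy free subgroups}
\end{center}

{\bf 0.1. Parabolic subgroups.}
A real or $p$-adic simple group of rank 1 is transitive on the boundary of
its symmetric space or tree. The stabilizer of a boundary point
(a {\it parabolic subgroup}) is therefore cocompact, and it has the same
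large-scale geometry as the whole group. Cocompact lattices behave
differently: in a free group the stabilizer of a boundary point is at most cyclic.

Neretin \cite{Ner} attached groups of {\it hierarchomorphisms} to any group
$\Gamma$ acting on a tree. One cuts finitely many edges and reassembles the
pieces by elements of $\Gamma$. For the modular group this gives the Thompson
group ${\rm V}$, see \cite{CFP}. We shall see that the rank 1 picture comes back for
discrete groups of this kind.

The earlier results closest to ours are the following.

\smallskip

$1^\circ$. In the locally compact group of hierarchomorphisms of a Bruhat--Tits
tree, parabolic subgroups are cocompact. Caprace, Le Boudec and Matte Bon
\cite{CLM} proved that up to finite index there are no other proper closed
cocompact subgroups.

\smallskip

$2^\circ$. (Whyte, \cite{Why}) If a finitely generated group $A$ is nonamenable, then the
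projection $A\times\Z/q\Z\to A$ is at bounded distance from a bijection.

\smallskip

$3^\circ$. (Dyubina, \cite{Dyu}) The geometry of a wreath product does not change
when the group of lamps is replaced by a bi-Lipschitz equivalent one. As a
consequence, virtual solvability is not a quasi-isometry invariant.

\smallskip

$4^\circ$. (Le Boudec, \cite{LeB}) Certain groups of automorphisms of a tree
with almost prescribed local action share a Cayley graph with
a wreath product of a finite group and a virtually free group.
Here both groups contain free subgroups.

\smallskip

{\bf 0.2. The aims of the paper.}
Our first aim is to compare a discrete group of hierarchomorphisms with its parabolic
subgroup. Let $G$ be a finitely generated group of hierarchomorphisms of the modular tree
that contains the modular group and the re-gluing of two neighbouring branches.
Let $P$ be the stabilizer of a cusp. We prove that

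\smallskip

{\it $G$ and $P$ are bi-Lipschitz equivalent, unless $P$ is amenable}

\smallskip

\noindent
(Theorem 2.2). The index of $P$ is infinite, so the equivalence is not the inclusion.
For instance, the simple group ${\rm V}$ is quasi-isometric to a subgroup that maps onto $\Z$.

The group $G$ always contains a non-abelian free subgroup, but $P$ need not contain one.
This leads to our second aim. It is a known problem, usually attributed to Farb and Whyte
(see the discussion in \cite{EGS}), whether the existence of a non-abelian free subgroup is a
quasi-isometry invariant of finitely generated groups. The same can be asked about
satisfying a law. We know of no earlier answer to either question. Both answers are
negative, and one pair of groups shows this (Corollary 5.2):

\smallskip

{\it Let $A$ be the free Burnside group of exponent $665$ on two generators, and let $F_2$ be the
free group of rank $2$. The wreath product $A\wr F_2$ is bi-Lipschitz equivalent to a finitely
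generated group satisfying the law $[x,y]^{5985}=1$.}

\smallskip

The two results have the same mechanism. An element of the big group is an element
of the small group together with a stack of digits, which records the way to the
boundary point. A generator changes only the top of the stack. Next to each digit sits
a copy of a nonamenable group, which cannot be touched while the digit is buried.
By $2^\circ$, the digit can be hidden in this copy at bounded cost.

Our counterexamples are not finitely presented, and we do not settle the two questions for
finitely presented groups. Also, Theorem 2.2 does not apply to planar hierarchomorphisms
(the Thompson group ${\rm T}$), since the re-gluings are not planar.

\smallskip

{\bf 0.3. The plan of the paper.}
Section 1 fixes notation and recalls $2^\circ$ with its proof.

In Section 2 we define the groups, give examples and state Theorem 2.2.

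In Section 3 we show how a group can absorb a stack of digits.

In Section 4 we find an Iwasawa type decomposition of $G$ and prove Theorem 2.2.

In Section 5 we construct the group with a law. This section depends only on Section 1.

\sect{Notation and terminology}

{\bf 1.1. Bi-Lipschitz equivalence.}
A bijection between the vertex sets of two graphs is {\it bi-Lipschitz} if both it and its
inverse send adjacent vertices to vertices joined by paths of uniformly bounded length.
If one of the graphs is connected, then so is the other.

The {\it Cayley graph} of a group $G$ with respect to a finite set $\Sigma$ has the edges
$[g,gs]$, where $s\in\Sigma$. It is connected iff $\Sigma$ generates $G$. Two finitely generated
groups are {\it bi-Lipschitz equivalent} if there is a bi-Lipschitz bijection between
their connected Cayley graphs. Such groups are quasi-isometric.

\smallskip

{\bf 1.2. Wreath products.}
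We write $A^{(X)}$ for the group of finitely supported functions from a set $X$
to a group $A$. If a group $Q$ acts on $X$, then we can form $A^{(X)}\rtimes Q$.
For the action of $Q$ on itself by left translations, this is the wreath product $A\wr Q$.

By a {\it free subgroup} we always mean a non-abelian one. The class of groups without
free subgroups is closed under extensions and directed unions.

\smallskip

{\bf 1.3. Hiding a digit.}
The following lemma is the fact $2^\circ$.

\smallskip

{\sc Lemma 1.1.} {\it Let $A$ be a nonamenable group, and let $q\ge2$. There exist a bijection
$\theta:A\times\Z/q\Z\to A$ and a finite set $\Delta\subset A$ such that}
\begin{equation}\label{theta}
\theta(1,0)=1,\qquad \theta(a,e)\in a\Delta\quad\text{\it for all $a$, $e$}.
\end{equation}

{\sc Proof.} By the F\o lner criterion, there are a finite set $E_0\subset A$ and $\varepsilon>0$
such that $|UE_0|\ge(1+\varepsilon)|U|$ for all finite $U\subset A$. A suitable power $E$ of $E_0$ satisfies
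$|UE|\ge q|U|$. By the Hall marriage theorem, there is an injection
$\kappa:A\times\Z/q\Z\to A$ with $\kappa(a,e)\in aE$. In the opposite direction we have the
injection $a\mapsto(a,0)$. The Cantor--Bernstein construction gives a bijection $\theta$
such that each value $\theta(a,e)$ equals $\kappa(a,e)$ or $a$. Composing it, if necessary, with a
transposition of two elements of $A$, we get $\theta(1,0)=1$.
\hfill$\square$

\sect{Hierarchomorphisms and parabolic subgroups}

{\bf 2.1. The tree and the cones.}
We label the vertices of the trivalent tree $\T_2$ by nonempty finite words in the letters
$0$, $1$. A word $w$ is adjacent to $w0$ and $w1$, and the word $0$ is adjacent to the word $1$.
The length of $w$ is $|w|$. The absolute $\Abs$ is the set of infinite sequences of zeros and ones.

Fix a set $Y$, possibly empty, and attach a copy of it to each vertex:
$$\Omega=\Abs\sqcup(\Vt\times Y).$$
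We write $wy$ instead of $(w,y)$. A {\it tail} is an element of $\Omega\sqcup Y$.
For a nonempty word $w$ and a tail $x$, the concatenation $wx$ is a point of $\Omega$.
The {\it cone} $[w]$ is the set of all such points. Thus
$$\Omega=[0]\sqcup[1],\qquad [w]=wY\sqcup[w0]\sqcup[w1].$$
Below, a formula containing $x$ is meant to hold for all tails $x$.

\smallskip

{\bf 2.2. The group $\Hier_Y$.}
A bijection $g$ of $\Omega$ is {\it regular} on the cone $[w]$ if $g(wx)=w'x$ for some nonempty
word $w'$. It is a {\it hierarchomorphism} if $g(\Abs)=\Abs$ and, for some $\ell$, it is regular on
all cones $[w]$ with $|w|=\ell$. The images of these cones cover $\Abs$, so $g^{-1}$ is
a hierarchomorphism too. Hierarchomorphisms form a group, which we denote by $\Hier_Y$.

\smallskip

{\sc Remark.} For $Y=\varnothing$ this is the small group of hierarchomorphisms of the modular
tree in the sense of \cite{Ner}, that is, the Thompson group ${\rm V}$. For a one-point set $Y$
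it is the large group of \cite{Ner}.

\smallskip

{\bf 2.3. The modular group and the re-gluings.}
An automorphism of $\T_2$ acts on $\Omega$ without changing the $Y$-coordinate.
The modular group $\Gamma={\rm PSL}_2(\Z)$ is generated by the automorphisms
$$\iota:\ 0x\leftrightarrow1x;\qquad\qquad
\rho:\ 0x\mapsto10x\mapsto11x\mapsto0x,\quad 1y\mapsto 1y\ \ (y\in Y).$$
Using $\iota$ we can make the first letter of a word equal to $1$, and then $\rho$ or $\rho^{-1}$
replaces the first two letters by $0$. Hence
\begin{equation}\label{trans}
\text{for any nonempty words $u$, $v$ there is $\gamma\in\Gamma$ with $\gamma(ux)=vx$.}
\end{equation}

For a nonempty word $w$, the {\it re-gluing} $\sigma_w$ interchanges $w0x$ and $w1x$ and fixes
all other points. By (\ref{trans}), all re-gluings are conjugate under $\Gamma$.
So they all belong to the group
$$L=\langle\iota,\rho,\sigma_0\rangle\subset\Hier_Y.$$
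This group consists of automorphisms of $\T_2$. It is a group of the type mentioned in $4^\circ$.

\smallskip

{\bf 2.4. The parabolic subgroup.}
Let $L\subset G\subset\Hier_Y$ be a group. We use the following notation.

\smallskip

--- $P$ is the stabilizer in $G$ of the point $\omega=000\ldots\in\Abs$;

--- $B$ is the subgroup of elements of $G$ that fix the cone $[0]$ pointwise;

--- $t\in\Gamma$ is an element such that $t(00x)=0x$.

\smallskip

If $p\in P$ and $n$ is large, then $p(0^nx)=0^mx$ for some $m$. Put $\chi(p)=n-m$.
This is the pseudoderivative of \cite{Ner} at the point $\omega$. It is a homomorphism
$\chi:P\to\Z$.

\smallskip

{\sc Lemma 2.1.} {\it We have}
\begin{equation}\label{asc}
\chi(t)=1,\qquad tBt^{-1}\subset B,\qquad \ker\chi=\bigcup_{n\ge0}t^{-n}Bt^n.
\end{equation}

{\sc Proof.} Since $t^{-n}[0]=[0^{n+1}]$, the group $t^{-n}Bt^n$ is the pointwise stabilizer of
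$[0^{n+1}]$ in $G$. These groups increase with $n$, and their union is $\ker\chi$.
\hfill$\square$

\smallskip

{\sc Theorem 2.2.} {\it Let $G$ be a finitely generated group, $L\subset G\subset\Hier_Y$.}

\smallskip

a) {\it The group $P$ is finitely generated.}

\smallskip

b) {\it If $P$ is nonamenable, then $G$ and $P$ are bi-Lipschitz equivalent.}

\smallskip

The proof is completed in 4.3. The assumption in b) is necessary, since $G\supset\Gamma$
is nonamenable and amenability is a quasi-isometry invariant.

\smallskip

{\bf 2.5. Example: the Thompson group ${\rm V}$.}
Let $Y=\varnothing$ and $G={\rm V}$. Then $B\simeq{\rm V}$ is nonamenable. By (\ref{asc}), $P$ is an
ascending HNN extension of $B$.

\smallskip

{\sc Corollary 2.3.} {\it The simple group ${\rm V}$ is bi-Lipschitz equivalent to the stabilizer
of $\omega$, which is an ascending HNN extension of ${\rm V}$.}

\smallskip

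{\bf 2.6. Example: lamps at the vertices.}
Let a finitely generated group $H$ act faithfully on a nonempty set $Y$. Let it act on the
subset $1Y\subset\Omega$ and fix the other points. Put $G=\langle L,H\rangle$. Then
$$G=H^{(\Vt)}\rtimes L,\qquad P=H^{(\Vt)}\rtimes L_\omega,$$
where $L_\omega$ is the stabilizer of $\omega$ in $L$.

An element of $L\cap B$ fixes the vertices $0$ and $1$, so it preserves the lengths of words.
Being a hierarchomorphism, it changes only the first $\ell$ letters of each word, for some $\ell$.
For a given $\ell$ such automorphisms form a finite group. Hence $L\cap B$ is locally finite.
By Lemma 2.1 applied to $L$, the group $L_\omega$ is (locally finite)-by-cyclic.
So if $H$ has no free subgroups, then $P$ has none. If $H$ is also nonamenable (such groups exist,
\cite{Ols}, \cite{Adi}), then $P$ is bi-Lipschitz equivalent to $G\supset{\rm PSL}_2(\Z)$.

Take for $H$ the Thompson group ${\rm F}$ acting on $Y=\{0,1\}^{\mathbb N}$. It has no free subgroups
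\cite{BS}, and it is nonamenable by the recent theorem of \cite{OAI}, see also \cite{KL}
(we use this theorem only here). Encode tails by binary sequences according to the rules
$$c(0x)=00\,c(x),\qquad c(1x)=01\,c(x),\qquad c(y)=1y\quad(y\in Y).$$
This identifies $\Omega$ with the set of sequences beginning with $0$, and the generators of $G$
become prefix replacements. So $G$ embeds in ${\rm V}$.

\smallskip

{\sc Corollary 2.4.} {\it The group ${\rm V}$ has finitely generated bi-Lipschitz equivalent
subgroups $P\subset G$ such that $G$ contains a free subgroup and $P$ does not.}

\sect{Absorption of a stack}

{\it In this section $P$ is an arbitrary group with a homomorphism $\chi:P\to\Z$, an element $t$
and a subgroup $B$ satisfying {\rm(\ref{asc})}.}

\smallskip

{\bf 3.1. Two graphs.}
Let $\cO$ be the set of sequences $\alpha=\alpha_1\alpha_2\ldots$ of zeros and ones with
finitely many ones. We regard $\alpha$ as a stack with top $\alpha_1$.

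Let $S\subset B$ be a finite symmetric set. Denote by $\cC(S)$ the Cayley graph of $P$ with
respect to $S\cup\{t\}$. Denote by $\wt\cC(S)$ the graph with the vertex set $P\times\cO$
and the edges
$$\bigl[(p,\alpha),(ps,\alpha)\bigr],\quad s\in S;\qquad\qquad
\bigl[(p,\alpha),(pt,e\alpha)\bigr],\quad e\in\{0,1\}.$$
So multiplication by $t$ puts an arbitrary digit on the stack, and multiplication by $t^{-1}$
erases the top digit.

\smallskip

{\sc Theorem 3.1.} {\it Let $A\subset B$ be a nonamenable subgroup that commutes elementwise with
$tBt^{-1}$ and meets it trivially. Let $\Delta\subset A$ be as in Lemma {\rm1.1} with $q=2$.
If $S\supset\Delta$, then there is a bi-Lipschitz bijection $\wt\cC(S)\to\cC(S)$.}

\smallskip

The proof occupies 3.2--3.4.

\smallskip

{\bf 3.2. Coordinates on $\ker\chi$.}
Put $N=\ker\chi$. For $j\in\Z$ and $g\in P$ we write
$$g^{(j)}=t^jgt^{-j},\qquad A_j=t^jAt^{-j},\qquad B_j=t^jBt^{-j}.$$
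The groups $B_j$ decrease as $j$ grows, and their union is $N$. The group $A_j\subset B_j$
commutes with $B_{j+1}$. In particular, different groups $A_j$ commute with each other.

Consider a product $a_1^{(i_1)}\cdots a_r^{(i_r)}$ with $i_1<\dots<i_r\le j$ and $a_1\ne1$.
It does not belong to $B_{j+1}$, since otherwise $a_1^{(i_1)}\in B_{i_1+1}$. Therefore the group
$D_j$ generated by all $A_i$ with $i\le j$ is their direct sum, and $D_j\cap B_{j+1}=\{1\}$.
Since $D_j$ commutes with $B_{j+1}$, it acts on $N/B_{j+1}$ by right multiplications,
and this action is free.

Choose a representative in each orbit, taking the trivial coset for its own orbit.
For $n\in N$, the coset $nB_{j+1}$ is obtained from a representative by a unique $d\in D_j$.
Define $\lambda_j(n)\in A$ by the condition that $\lambda_j(n)^{(j)}$ is the $A_j$-component of $d$.

\smallskip

{\sc Lemma 3.2.} a) {\it $\lambda_j(nb)=\lambda_j(n)$ for $b\in B_{j+1}$.}

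\smallskip

b) {\it For $a\in A$, we have $\lambda_j(na^{(j)})=\lambda_j(n)a$, and
$\lambda_j(na^{(i)})=\lambda_j(n)$ if $i\ne j$.}

\smallskip

c) {\it For a given $n$, we have $\lambda_j(n)=1$ for all sufficiently negative $j$.}

\smallskip

{\sc Proof.} Statement a), and statement b) for $i\le j$, are immediate from the definition.
For $i>j$, statement b) follows from a). If $j$ is sufficiently negative, then $n\in B_{j+1}$,
and this gives c). \hfill$\square$

\smallskip

{\bf 3.3. The bijection.}
Each element of $P$ has a unique form $nt^h$ with $n\in N$, $h\in\Z$. Define
$\Phi:P\times\cO\to P$ by
\begin{equation}\label{Phi}
\Phi(nt^h,\alpha)=nzt^h,\qquad
z=\prod_{j<h}\Bigl(\lambda_j(n)^{-1}\,\theta\bigl(\lambda_j(n),\alpha_{h-j}\bigr)\Bigr)^{(j)}.
\end{equation}
The factors commute. Almost all of them are trivial, by Lemma 3.2.c and $\theta(1,0)=1$.
By Lemma 3.2.b,
\begin{equation}\label{coord}
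\lambda_j(nz)=\theta\bigl(\lambda_j(n),\alpha_{h-j}\bigr)\qquad\text{for all }j<h.
\end{equation}

Let $m\in N$. For $j<h$ put $(a_j,e_j)=\theta^{-1}(\lambda_j(m))$; almost all these pairs
equal $(1,0)$. By (\ref{Phi}) and (\ref{coord}), the only possible preimage of $mt^h$ is given by
$$\alpha_i=e_{h-i},\qquad n=m\prod_{j<h}\bigl(\lambda_j(m)^{-1}a_j\bigr)^{(j)}.$$
For this $n$ we have $\lambda_j(n)=a_j$ when $j<h$, so it is indeed a preimage. Thus $\Phi$ is a bijection.

\smallskip

{\bf 3.4. Images of edges.}
Let $p=nt^h$ and $s\in B$. Then $ps=ns^{(h)}t^h$, and $s^{(h)}\in B_{j+1}$ for all $j<h$.
So the element $z$ in (\ref{Phi}) is the same for $p$ and $ps$, and it commutes with $s^{(h)}$. Hence
\begin{equation}\label{e1}
\Phi(ps,\alpha)=\Phi(p,\alpha)\,s .
\end{equation}
When we pass from $(p,\alpha)$ to $(pt,e\alpha)$, the factors of $z$ with $j<h$ do not change.
One new factor $\delta^{(h)}$ appears, where $\delta=\lambda_h(n)^{-1}\theta(\lambda_h(n),e)$. Hence
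\begin{equation}\label{e2}
\Phi(pt,e\alpha)=\Phi(p,\alpha)\,\delta\,t,\qquad \delta\in\Delta .
\end{equation}
Thus $\Phi$ sends adjacent vertices to vertices at distance at most 2.

Conversely, by (\ref{e1}) each edge $[g,gs]$ of $\cC(S)$ with $s\in S$ is the image of an edge.
Consider an edge $[g,gt]$, and write $\Phi^{-1}(gt)$ in the form $(pt,e\alpha)$.
By (\ref{e2}) and (\ref{e1}), $g=\Phi(p,\alpha)\delta=\Phi(p\delta,\alpha)$.
The vertices $(p\delta,\alpha)$ and $(pt,e\alpha)$ are both within distance 1 of $(p,\alpha)$.
Theorem 3.1 is proved. \hfill$\square$

\sect{Iwasawa decomposition}

We return to the notation of Section 2. Now $\cO$ is a subset of $\Abs$.

\smallskip

{\bf 4.1. The elements $k_\alpha$.}
For $\alpha\in\cO$ consider the finite product
$$k_\alpha=\cdots\sigma_{00}^{\alpha_3}\,\sigma_0^{\alpha_2}\,\iota^{\alpha_1}\in L.$$
It straightens the ray leading to $\alpha$. Namely, $k_\alpha(\alpha)=\omega$, and for $j\ge1$,
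$y\in Y$,
$$k_\alpha(\alpha_1\dots\alpha_j\,y)=0^jy,\qquad
k_\alpha(\alpha_1\dots\alpha_{j-1}\overline\alpha_j\,x)=0^{j-1}1\,x,$$
where $\overline\alpha_j=1-\alpha_j$. We extend $k_\alpha$ to all tails by the identity on $Y$.
For a nonempty word $u$ and $\beta\in\cO$, these formulas show the following.

\smallskip

(i) $k_{u\beta}(ux)=0^{|u|}k_\beta(x)$.

(ii) $k_{u\beta}$ maps $\Omega\setminus[u]$ onto $\Omega\setminus[0^{|u|}]$, and this restriction
does not depend on $\beta$.

\smallskip

{\sc Lemma 4.1.} {\it Let $u$, $v$ be nonempty words, and let $g,c\in\Hier_Y$.}

\smallskip

a) {\it If $g(ux)=vx$, then $k_{v\beta}\,g\,k_{u\beta}^{-1}$ does not depend on $\beta\in\cO$,
and it sends $0^{|u|}x$ to $0^{|v|}x$.}

\smallskip

b) {\it If $c(0^{|u|}x)=0^{|v|}x$, then $k_{v\beta}^{-1}\,c\,k_{u\beta}$ does not depend on $\beta\in\cO$.}

\smallskip

{\sc Proof.} a) By (i), on the cone $[0^{|u|}]$ the three maps act as
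$$0^{|u|}x\ \mapsto\ u\,k_\beta^{-1}(x)\ \mapsto\ v\,k_\beta^{-1}(x)\ \mapsto\ 0^{|v|}x.$$
On the complement they act as
$$\Omega\setminus[0^{|u|}]\ \to\ \Omega\setminus[u]\ \to\ \Omega\setminus[v]\ \to\ \Omega\setminus[0^{|v|}],$$
and by (ii) no arrow depends on $\beta$.

b) By (i), the product sends $ux$ to $vx$. By (ii), its restriction to $\Omega\setminus[u]$
is again a composition of three maps that do not depend on $\beta$. \hfill$\square$

\smallskip

{\bf 4.2. The decomposition.}
Let $g\in G$. Since $g^{-1}$ is regular on some cone $[0^n]$, the point $\alpha=g^{-1}\omega$
belongs to $\cO$. Then $gk_\alpha^{-1}\in P$. Conversely, $g=pk_\alpha$ with $p\in P$ implies
$\alpha=g^{-1}\omega$. So we have a bijection
\begin{equation}\label{Iw}
P\times\cO\to G,\qquad (p,\alpha)\mapsto p\,k_\alpha .
\end{equation}
The elements $k_\alpha$ play the role of the maximal compact subgroup.

\smallskip

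{\sc Proposition 4.2.} {\it Let $\Sigma$ be a finite symmetric generating set of $G$.
There is a finite set $S_0\subset B$ with the following property. For each finite symmetric $S$ with
$S_0\subset S\subset B$, the map {\rm(\ref{Iw})} is a bi-Lipschitz bijection from $\wt\cC(S)$ to
the Cayley graph of $G$.}

\smallskip

{\sc Proof.} The images of the ends of an edge of $\wt\cC(S)$ differ by the right factor
$$k_\alpha^{-1}s\,k_\alpha\quad(s\in S)\qquad\text{or}\qquad k_\alpha^{-1}t\,k_{e\alpha}.$$
We have $s(0x)=0x$ and $t(00x)=0x$. Apply Lemma 4.1.b with $u=v=\alpha_1$ in the first case, and
with $u=e\alpha_1$, $v=\alpha_1$ in the second. The factor depends only on $s$, $e$, $\alpha_1$.
So it takes finitely many values, and its word length is bounded.

Now we treat the inverse map. Choose $\ell\ge1$ such that all elements of $\Sigma$ are regular on all cones
$[v]$ with $|v|=\ell$. For $g\in\Sigma$ and such $v$, define the word $u$ by $g^{-1}(vx)=ux$.
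By Lemma 4.1.a, the element $c=k_{v\beta}\,g\,k_{u\beta}^{-1}\in P$ depends only on $g$ and $v$, and
$$p\,k_{v\beta}\cdot g=pc\,k_{u\beta}.$$
Thus we must join the vertices $(p,v\beta)$ and $(pc,u\beta)$. The element
$s=t^{|v|}c\,t^{-|u|}$ acts as
$$0x\ \mapsto\ 0^{|u|+1}x\ \mapsto\ 0^{|v|+1}x\ \mapsto\ 0x,$$
so $s\in B$. Let $S_0$ be the finite set of these elements $s$, for all $g$ and $v$.
Erase the digits of $v$, multiply by $s$, and put the digits of $u$ on the stack:
$$(p,v\beta)\ \to\ (pt^{-|v|},\beta)\ \to\ (pct^{-|u|},\beta)\ \to\ (pc,u\beta).$$
This path has length at most $|v|+1+|u|$, which is bounded. \hfill$\square$

\smallskip

{\bf 4.3. Proof of Theorem 2.2.}
a) By Proposition 4.2, the graph $\wt\cC(S)$ is connected for $S\supset S_0$.
It projects onto $\cC(S)$, so $S\cup\{t\}$ generates $P$.

b) If $B$ were amenable, then $P$ would be amenable by (\ref{asc}). So $B$, the group of elements of $G$
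supported in $[1]$, is nonamenable. Let $A$ be the group of elements of $G$ supported in $t[01]$.
By (\ref{trans}) it is conjugate to $B$, hence nonamenable. The set $t[01]$ is disjoint from
$t[00]=[0]$, so $A\subset B$. It is also disjoint from $t[1]$, which supports $tBt^{-1}$.
So $A$ commutes with $tBt^{-1}$ and meets it trivially.

Take $S\supset S_0\cup\Delta$. By Proposition 4.2 and Theorem 3.1, the Cayley graphs of $G$ and $P$
are both bi-Lipschitz equivalent to $\wt\cC(S)$. \hfill$\square$

\sect{The tree of the free group and a group with a law}

The group $L_\omega$ contains all finite 2-groups, so the parabolic subgroups of Section 2 satisfy no law.
The reason is that the branches at different vertices are re-glued independently.
We now re-glue the branches at all vertices of a horocycle at once.

\smallskip

{\bf 5.1. Statement.}

\smallskip

{\sc Theorem 5.1.} {\it There is a solvable group $Q$, acting on the $4$-valent tree $\T_3$, with the following properties.}

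\smallskip

a) {\it $Q$ has a normal subgroup of exponent dividing $9$ with quotient $\Z$.}

\smallskip

b) {\it For each finitely generated nonamenable group $A$, the group
$$P_A=A^{(\Vt(\T_3))}\rtimes Q$$
is finitely generated and bi-Lipschitz equivalent to $A\wr F_2$.}

\smallskip

The theorem is proved in 5.2--5.6.

Adian \cite{Adi} proved that the free Burnside group on two generators of odd exponent
$n\ge665$ is nonamenable. Let $A$ be this group. The kernel of $P_A\to\Z$ has exponent dividing $9n$
and contains all commutators. Thus we obtain the following statement.

\smallskip

{\sc Corollary 5.2.} {\it Let $A$ be the free Burnside group on two generators of odd exponent $n\ge665$.
Then $A\wr F_2$ is bi-Lipschitz equivalent to a finitely generated group satisfying the law
$[x,y]^{9n}=1$. In particular, neither containing a free subgroup nor satisfying a law is a
quasi-isometry invariant of finitely generated groups.}

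\smallskip

{\bf 5.2. Horocyclic coordinates.}
We use the standard model of $\T_3$ with a distinguished end. A vertex is a pair $(h,\xi)$, where
$h\in\Z$ is its {\it level} and $\xi=(\xi_j)_{j<h}$ is a sequence in $\Z/3\Z$ with finitely many nonzero terms.
The {\it parent} of $(h,\xi)$ is obtained by deleting $\xi_{h-1}$. So each vertex has one parent and three
{\it children}. The {\it ancestors} of a vertex of level $h$ are its parent, the parent of its parent,
and so on. There is exactly one ancestor on each level $j<h$. Put $o=(0,0)$, and
write $\Vt=\Vt(\T_3)$.

The group $D=(\Z/3\Z)^{(\Z)}$ and the shift $t$ act by automorphisms of the tree:
$$\tau\cdot(h,\xi)=\bigl(h,(\xi_j+\tau_j)_{j<h}\bigr),\qquad
t\cdot(h,\xi)=\bigl(h+1,(\xi_{j-1})_{j<h+1}\bigr).$$
They generate the lamplighter group $\Lambda=D\rtimes\langle t\rangle$, in which
$(t\tau t^{-1})_j=\tau_{j-1}$.

\smallskip

{\bf 5.3. The group $Q$.}
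Let $C=(\Z/3\Z)^{(\Vt)}$. Define the horocyclic Radon transform $R:C\to D$ by
$$(Rf)_j=\sum_{u\text{ of level }j}f(u).$$
The group $D$ preserves levels, and $t$ raises them by 1. Hence
$$R(\tau\cdot f)=Rf,\qquad R(t\cdot f)=t\,(Rf)\,t^{-1}.$$
Therefore both maps
$$(f,\tau t^h)\mapsto\tau t^h,\qquad\qquad (f,\tau t^h)\mapsto(Rf)\,t^h$$
are homomorphisms $C\rtimes\Lambda\to\Lambda$. We define $Q$ as the subgroup on which they coincide:
$$Q=\bigl\{(f,(Rf)\,t^h):\ f\in C,\ h\in\Z\bigr\}.$$
It acts on the tree through $\Lambda$. The kernel of the homomorphism $h:Q\to\Z$ lies in $C\rtimes D$.
So this kernel is metabelian of exponent dividing 9. This proves a) and the solvability of $Q$.

\smallskip

{\bf 5.4. The two Cayley graphs.}
Fix a finite symmetric generating set $\Sigma$ of $A$.

An element of $P_A$ is a triple $(\varphi,f,h)$, where $\varphi\in A^{(\Vt)}$, $f\in C$, $h\in\Z$.
Its {\it position} is the image of the vertex $o$,
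\begin{equation}\label{pos}
v=\bigl(h,\ ((Rf)_j)_{j<h}\bigr).
\end{equation}
Let $\cC$ be the Cayley graph of $P_A$ with respect to the following elements:
the elements $s\in\Sigma$ placed at $o$; the element $r=(1,\delta_o,0)$, where $\delta_o$ is the
indicator of $o$; and $t=(1,0,1)$. Right multiplications by them act as follows.

\smallskip

--- $s$ replaces $\varphi(v)$ by $\varphi(v)s$. The position does not change.

--- $r$ adds 1 to $f(v)$. The position does not change, since $v$ has level $h$.

--- $t$ replaces $h$ by $h+1$. The position moves to a child of $v$.

\smallskip

\noindent
Consequently, $t^{-1}$ moves the position to the parent of $v$.

Next, let $\cG$ be the graph whose vertices are the pairs $(\psi,v)\in A^{(\Vt)}\times\Vt$.
An edge either replaces $\psi(v)$ by $\psi(v)s$ with $s\in\Sigma$, or moves $v$ to an adjacent vertex.
The Cayley graph of $F_2$ is isomorphic to $\T_3$. Hence $\cG$ is isomorphic to the Cayley
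graph of $A\wr F_2$ for the usual generating set.

\smallskip

{\bf 5.5. The bijection.}
Take $\theta$ and $\Delta$ from Lemma 1.1 with $q=3$. Define
$\Psi(\varphi,f,h)=(\psi,v)$, where $v$ is the position (\ref{pos}) and
\begin{equation}\label{Psi}
\psi(u)=\begin{cases}
\varphi(u),&\text{if $u$ is an ancestor of $v$;}\\
\theta\bigl(\varphi(u),f(u)\bigr),&\text{otherwise (in particular, for $u=v$).}
\end{cases}
\end{equation}
The function $\psi$ is finitely supported, since $\theta(1,0)=1$.

\smallskip

{\sc Lemma 5.3.} {\it $\Psi$ is a bijection from $P_A$ to the set of vertices of $\cG$.}

\smallskip

{\sc Proof.} Let $\psi$ and $v=(h,\xi)$ be given. Formula (\ref{Psi}) determines $\varphi$
everywhere, and it determines $f$ outside the ancestors of $v$. Both are finitely supported.
Let $u_j$ be the ancestor of $v$ of level $j<h$. Condition (\ref{pos}) is equivalent to
\begin{equation}\label{anc}
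f(u_j)=\xi_j-\sum_{u\text{ of level }j,\ u\ne u_j}f(u)\qquad\text{for all }j<h.
\end{equation}
This determines the remaining values of $f$, and almost all of them are zero.
So $(\psi,v)$ has exactly one preimage. \hfill$\square$

\smallskip

{\bf 5.6. Images of edges.}
Right multiplication by $s\in\Sigma$ or by $r$ preserves $v$ and changes $\psi$ only at $v$.
By (\ref{theta}), the value $\psi(v)$ is multiplied on the right by an element of the finite set
$\Delta^{-1}(\Sigma\cup\{1\})\Delta$. Right multiplication by $t$ moves the position to a child
and adds $v$ to the set of ancestors. So again $\psi$ changes only at $v$, this time by an element of
$\Delta^{-1}$. In all cases the images of adjacent vertices of $\cC$ are at bounded distance in $\cG$.

Conversely, consider an edge of $\cG$ that replaces $\psi(v)$ by $\psi(v)s$. In the preimage,
the pair $(\varphi(v),f(v))=\theta^{-1}(\psi(v))$ changes. Nothing else changes: the vertex $v$ has
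level $h$, so it does not occur in (\ref{anc}). The value $\varphi(v)$ is multiplied on the right by an element
of $\Delta s\Delta^{-1}$, and $f(v)$ is adjusted by a power of $r$. So the two preimages are joined in
$\cC$ by a path of bounded length.

Finally, consider an edge joining $(\psi,v)$ and $(\psi,v')$, where $v'$ is a child of $v$.
Let $g=\Psi^{-1}(\psi,v')$. By the first paragraph, $\Psi(gt^{-1})=(\psi',v)$, where $\psi'$ coincides with $\psi$
outside $v$ and $\psi'(v)\in\psi(v)\Delta$. So $(\psi',v)$ and $(\psi,v)$ are joined by a bounded
number of edges of the type just considered. Hence $\Psi^{-1}(\psi,v)$ is at bounded
distance from $gt^{-1}$, and therefore from $g$.

Thus $\Psi:\cC\to\cG$ is bi-Lipschitz. Since $\cG$ is connected, so is $\cC$.
Hence $P_A$ is finitely generated and bi-Lipschitz equivalent to $A\wr F_2$.
Theorem 5.1 is proved. \hfill$\square$

\end{document}
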